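\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title{Dynamic Kyle Games with Heterogeneous Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the multi-period Kyle model has a linear equilibrium for any number of strategic traders and assets and for every Gaussian information structure. Signals may be asymmetric, correlated and spread over time, and the horizon may be finite or, if the total variance of noise trading is finite, infinite. Traders are allowed to add private Gaussian noise to their orders, and an example with two rounds shows that the theorem is false otherwise. The proof writes each best response as the solution of a stochastic Fredholm equation and derives the required coercivity of price impact from market efficiency.

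We also show that in every linear equilibrium with $T$ rounds of equal noise variance, the closing price aggregates the initial information of all traders up to a mean squared error of order $1/\log T$. This rate cannot be improved.
\end{abstract}

\begin{description}
\item[Mathematics Subject Classification (2020):] 91A15, 91A27, 91G15, 93E20
\item[Keywords:] Kyle model, asymmetric information, linear equilibrium, price impact, stochastic Fredholm equation, information aggregation
\end{description}

\section{Introduction}\label{sec:intro}
In the model of Kyle \cite{Kyle}, an informed trader spreads her orders over a sequence of auctions and hides them among the orders of noise traders. A competitive market maker prices the asset at its conditional expectation given the order flow. The model is the standard account of how private information enters prices, and Kyle proved that it has a linear equilibrium. With several differently informed traders the problem is much harder. Each of them has to forecast the forecasts of the others, and can distort those forecasts by trading.

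Most dynamic results concern special information structures. Holden and Subrahmanyam \cite{HS} treated identically informed traders. Foster and Viswanathan \cite{FV94,FV96} treated nested signals and exchangeable signals, and reduced the equilibrium conditions to difference equations which they solved numerically. Back, Cao and Willard \cite{BCW} solved the exchangeable case in continuous time. Bernhardt and Miao \cite{BM} allowed general correlations and arrival dates, characterized linear equilibria, and computed examples. For related linear-quadratic Gaussian games with exogenous control costs, fixed-point characterizations were given by Vasal and Anastasopoulos \cite{VA} and recently by Babichenko \cite{Bab}.

A general existence theory is available for a single auction. Lambert, Ostrovsky and Panov \cite{LOP} proved that with one asset there is a unique linear equilibrium for essentially every Gaussian information structure. Caball\'e and Krishnan \cite{CK} treated several assets and symmetric traders. In a different direction, Ostrovsky \cite{Ost} considered finitely many states of the world and infinitely many auctions. He showed that for a large class of securities every equilibrium aggregates information, without establishing existence or a rate.

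To the best of our knowledge, it has remained open whether a linear equilibrium exists for general Gaussian information as soon as there are two auctions. There are two obstacles to a fixed-point argument. First, a trader's problem need not be concave, because the reactions of her rivals may make manipulation profitable. Second, nothing limits the size of orders except price impact, which is endogenous and could vanish.

We settle this problem by means of the approach of Neuman and Tuschmann \cite{NT} to network games with memory, which builds on \cite{ANT,ANV}. They regard each objective as a quadratic form in the whole control path, write the first-order conditions as stochastic Fredholm equations, and solve these by inverting time-truncations of a coercive operator. The same coercivity gives their uniform bounds on equilibria. No state variable is needed, so in our setting the hierarchy of beliefs never has to be described. In \cite{NT} all players share one filtration and coercivity is an assumption. Here information is private and depends on the strategies, and the main step is to prove coercivity.

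\paragraph{Our main contributions.}
\begin{itemize}
\item \textbf{Existence:} A linear equilibrium exists for any number of traders, assets and rounds, with no condition on the joint Gaussian law of payoffs, private signals and public news (Theorem~\ref{thm:finite}). The result extends to infinitely many rounds (Theorem~\ref{thm:infinite}). Orders may contain private Gaussian noise, and this cannot be dispensed with (Proposition~\ref{prop:bluff}).
\item \textbf{Coercivity:} We prove a matrix inequality which bounds price impact from below by the mispricing that the traders perceive (Proposition~\ref{prop:coercive}). It underlies both the existence and the convergence results.
\item \textbf{Convergence:} In every linear equilibrium with $T$ rounds of equal noise variance, the closing price predicts the payoff as well as the pooled initial signals do, up to an error of order $1/\log T$ with an explicit constant (Theorem~\ref{thm:rate}). This order is attained with two traders (Proposition~\ref{prop:sharp}).
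\end{itemize}
As in \cite{Kyle}, traders are risk neutral and noise trades are independent of all other variables. We make no claim about uniqueness.

\paragraph{Structure of the paper.} Sections~\ref{sec:finite} and \ref{sec:infinite} contain the existence results for finite and infinite horizons. Section~\ref{sec:conv} concerns the convergence of prices, and Section~\ref{sec:ex} gives two examples. The remaining proofs are in Sections~\ref{sec:pf-finite}--\ref{sec:pf-conv}.

\section{The Finite-Horizon Game}\label{sec:finite}
We fix notation in Section~\ref{sub:not}, define the game in Section~\ref{sub:def}, and state the existence theorem in Section~\ref{sub:main}.

\subsection{Notation and Volterra matrices}\label{sub:not}
We write $|\cdot|$ for the Euclidean and Frobenius norms, and $\|X\|=\E[|X|^2]^{1/2}$ for a random vector $X$. A sequence $x=(x_1,\dots,x_T)$ with $x_t\in\R^{d_t}$ is viewed as a vector of dimension $D=\sum_td_t$, with subvectors $x_{<t}$, $x_{\le t}$ and $x_{\ge t}$. A $D\times D$ block matrix $K=(K_{tk})$ is called \emph{Volterra} if $K_{tk}=0$ for $k>t$, and \emph{strictly Volterra} if $K_{tk}=0$ for $k\ge t$. In the latter case the resolvent $(I-K)^{-1}$ exists and is Volterra with identity blocks on the diagonal.

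\subsection{Definition of the finite-horizon game}\label{sub:def}
There are $N$ traders and $T$ rounds. In round $t$, $d_t$ assets with liquidation values $v_t\in\R^{d_t}$ are traded. The usual case is $v_t=v$ for all $t$, but it is useful in the proofs to let the list of assets vary.

Before round $t$, trader $i$ receives a private signal $s^i_t$. She then submits an order $x^i_t\in\R^{d_t}$, and noise traders submit $z_t$. The order flow
\[
y_t=\sum_{i=1}^Nx^i_t+z_t
\]
and a news vector $r_t$ are made public, and all orders are executed at the price $p_t$. Signals and news may be absent in any round. We write $s=(s^1,\dots,s^N)$. Each trader also has a private randomization device $\theta^i$.

\begin{assumption}\label{ass}
The finite-dimensional vectors $v_t,s^i_t,r_t$ are centered and jointly Gaussian. Each $z_t$ is centered Gaussian with positive definite covariance $\Xi_t$, and each $\theta^i$ is a sequence of independent standard normal variables. The vectors $z_t$, the devices $\theta^i$ and the family $(v,s,r)$ are mutually independent.
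\end{assumption}
Centering only shifts prices by constants. The covariance of $(v,s,r)$ is arbitrary and may be singular, so that signals can be shared by any groups of traders.

A \emph{strategy} of trader $i$ specifies each $x^i_t$ as a measurable function of $(s^i_{\le t},r_{<t},y_{<t},\theta^i)$. A \emph{linear triple} for trader $i$ is a triple $(K^i,\xi^i,\nu^i)$ in which $K^i$ is a strictly Volterra matrix, each $\xi^i_t$ is a linear function of $(s^i_{\le t},r_{<t})$, and the coordinates of $\nu^i$ lie in the closed linear span of $\theta^i$. It defines the \emph{linear strategy}
\[
x^i=K^iy+\xi^i+\nu^i,
\]
which is called \emph{pure} if $\nu^i=0$. A \emph{linear pricing rule} has the form $p=\Lambda y+\rho$, where $\Lambda$ is Volterra and $\rho_t$ is a linear function of $r_{\le t}$. The diagonal block $\Lambda_t:=\Lambda_{tt}$ is the price impact in round $t$. It need not be symmetric. Trader $i$ maximizes
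\[
J^i=\E\Big[\sum_{t=1}^Tx^i_t\cdot(v_t-p_t)\Big].
\]

\begin{definition}\label{def:eq}
A linear equilibrium consists of $N$ linear strategies and a linear pricing rule such that:
\begin{enumerate}
\item[(i)] prices are efficient, that is, $p_t=\E[v_t\mid y_{\le t},r_{\le t}]$ for all $t$;
\item[(ii)] with the pricing rule and the other strategies held fixed, no trader can increase $J^i$ by any strategy, linear or not, whose orders are square integrable.
\end{enumerate}
\end{definition}

\subsection{Main results for the finite-horizon game}\label{sub:main}
Fix a linear pricing rule and linear strategies of the traders $j\ne i$. Let $y^{i,0}$ and $p^{i,0}$ be the order flow and the prices which result if trader $i$ never trades, and set
\[
\Psi^i=\Big(I-\sum_{j\ne i}K^j\Big)^{-1},\qquad G^i=\Lambda\Psi^i,\qquad H^i=\tfrac12\big(G^i+(G^i)^\top\big),\qquad b^i_t=v_t-p^{i,0}_t.
\]
If she submits the orders $x$, then $y=y^{i,0}+\Psi^ix$ and $p=p^{i,0}+G^ix$. Her profit is therefore
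\begin{equation}\label{eq:J}
J^i(x)=\E\big[b^i\cdot x-x\cdot H^ix\big].
\end{equation}
This is a linear-quadratic objective with memory. The Volterra matrix $G^i$ includes the reactions of the other traders, and its diagonal blocks are $G^i_{tt}=\Lambda_t$. Let
\[
\G^i_t=\sigma\big(s^i_{\le t},r_{<t},y^{i,0}_{<t},\theta^i\big),\qquad \E^i_t=\E[\,\cdot\mid\G^i_t].
\]
By Lemma~\ref{lem:linear}, $\G^i_t$ is the information of trader $i$ in round $t$ whichever strategy she uses.

\begin{proposition}\label{prop:foc}
A strategy with square-integrable orders $x$ is a best response of trader $i$ if and only if $H^i$ is nonnegative definite and $x$ solves the stochastic Fredholm equation
\begin{equation}\label{eq:fredholm}
(\Lambda_t+\Lambda_t^\top)x_t=\E^i_t[b^i_t]-\sum_{k<t}G^i_{tk}x_k-\sum_{k>t}(G^i_{kt})^\top\E^i_t[x_k],\qquad 1\le t\le T.
\end{equation}
Equation \eqref{eq:fredholm} can also be written as $\E^i_t[v_t-p_t]=\sum_{k\ge t}(G^i_{kt})^\top\E^i_t[x_k]$.
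\end{proposition}
The condition on $H^i$ rules out profitable price manipulation, in the spirit of Huberman and Stanzl \cite{HuSt}.

The next result takes the place of the coercivity assumption in \cite{NT}. Define
\[
\delta^i_t=\E^i_t[v_t-p_t],\qquad V_t=\sum_{k\ge t}\tr(\Lambda_k\Xi_k).
\]
Thus $\delta^i_t$ is the mispricing expected by trader $i$, and $V_t$ is the expected loss of the noise traders from round $t$ onwards.

\begin{proposition}\label{prop:coercive}
In every linear equilibrium and in every round $t$,
\begin{equation}\label{eq:account}
\sum_{i=1}^N\E\big[\delta^i_t(x^i_t)^\top\big]=\Lambda_t\Xi_t.
\end{equation}
Moreover, for all $e\in\R^{d_t}$,
\begin{equation}\label{eq:key}
\sum_{i=1}^N\|e\cdot\delta^i_t\|^2+\sum_{i=1}^N\|e\cdot\Lambda_tx^i_t\|^2+2\|e\cdot\Lambda_tz_t\|^2\le4V_t\;e\cdot\Lambda_te.
\end{equation}
\end{proposition}

We measure the information which the traders jointly hold beyond the news by
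\[
g_t=\E[v_t\mid s_{\le t},r_{\le t}]-\E[v_t\mid r_{\le t}].
\]
Our main theorem is the following.

\begin{theorem}\label{thm:finite}
Under Assumption~\ref{ass}, a linear equilibrium exists. If in addition every $g_t$ has a nonsingular covariance matrix, then in every linear equilibrium all the matrices $\Lambda_t+\Lambda_t^\top$ are positive definite.
\end{theorem}
Propositions~\ref{prop:foc} and \ref{prop:coercive} and Theorem~\ref{thm:finite} are proved in Section~\ref{sec:pf-finite}.

\begin{remark}
For independent noise trades, Theorem~\ref{thm:finite} extends the existence theorem of \cite{LOP} from one round and one asset to any number of both. In their one-round model, the authors of \cite{LOP} also allow correlated noise trades and prove uniqueness. The condition in the second part of the theorem holds, for example, if there is one asset, there is no news, and some initial signal is correlated with the payoff. Past prices then reveal past order flows.
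\end{remark}

\begin{remark}
By Lemma~\ref{lem:linear}, the equilibrium orders of trader $i$ have the form $Qy^{i,0}+\xi+\nu$ for a linear triple $(Q,\xi,\nu)$. Dropping $\nu$ raises \eqref{eq:J} by $\E[\nu\cdot H^i\nu]$, so $H^i\nu=0$. In particular her strategy is pure whenever $H^i$ is positive definite.
\end{remark}

\section{The Infinite-Horizon Game}\label{sec:infinite}
We now let $t$ range over all positive integers, with $v_t=v\in\R^d$. Strategies and pricing rules are defined round by round as before. Let $J^i_n$ be the expected profit of trader $i$ over the first $n$ rounds.

\begin{definition}
Linear strategies and a linear pricing rule form a linear equilibrium of the infinite-horizon game if prices are efficient, each $J^i_n$ converges to a finite limit $J^i$, and no deviation of trader $i$ with square-integrable orders achieves $\limsup_nJ^i_n>J^i$.
\end{definition}

\begin{theorem}\label{thm:infinite}
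If Assumption~\ref{ass} holds and $\sum_t\tr\Xi_t<\infty$, then the infinite-horizon game has a linear equilibrium.
\end{theorem}
Theorem~\ref{thm:infinite} is proved in Section~\ref{sec:pf-infinite}.

\begin{remark}
The summability condition holds if the auctions take place at times increasing to a finite date and the noise trades are Brownian increments. This is the timing used in \cite{Ost}, although the information there is discrete and ours is Gaussian. A theorem of the same generality is not to be expected in continuous time, where identically informed traders admit no linear equilibrium in the sense of \cite{BCW}.
\end{remark}

\section{Convergence Results}\label{sec:conv}
We next ask whether prices come to reflect the pooled information of the traders. Let Assumption~\ref{ass} hold with $v_t=v\in\R^d$ and $\Xi_t=\sigma_t^2I$. A change of basis in the space of portfolios brings any noise covariances proportional to a fixed matrix into this form.

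By joint normality we can write
\[
\bar v:=\E[v\mid s^1_1,\dots,s^N_1]=\sum_{i=1}^N\bar v^i,
\]
where $\bar v^i$ is a linear function of $s^i_1$. Fix such a decomposition and set $B=\max\{\|\bar v\|^2,\sum_i\|\bar v^i\|^2\}$.

\begin{theorem}\label{thm:rate}
\begin{enumerate}
\item[(i)] If there are $T$ rounds and $\sigma_t=\sigma$ for all $t$, then every linear equilibrium satisfies
\[
\|v-p_T\|^2\le\|v-\bar v\|^2+\frac{33\,d\,B}{\log(T+1)}.
\]
\item[(ii)] In every linear equilibrium of the infinite-horizon game, $p_t\to\E[v\mid s,r]$ in $L^2$, where $(s,r)$ comprises the signals and news of all rounds.
\end{enumerate}
\end{theorem}
Theorem~\ref{thm:rate} is proved in Section~\ref{sec:pf-conv}.

\begin{remark}
If all signals arrive before the first round and there is no news, part (i) says that $\|\bar v-p_T\|^2\le33dB/\log(T+1)$. The bound does not depend on $\sigma$, so it covers the high-frequency scaling $\sigma^2=1/T$. For independent signals $B\le\|v\|^2$, and the bound is also uniform in $N$. Part (ii) is a Gaussian counterpart of the aggregation theorem of \cite{Ost}. The idea of comparing a one-round deviation with the finite losses of the noise traders comes from that paper, and \eqref{eq:key} is a quantitative form of it.
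\end{remark}

\section{Illustrative Examples}\label{sec:ex}
The two examples show that Theorems~\ref{thm:finite} and \ref{thm:rate} are sharp. In both there is one asset, there is no news, and $\Xi_t=1$.

\subsection{A market in which some trader must randomize}
Let $T=2$ and $N=4$. Let $a$ and $u$ be independent standard normal variables, and let $v=u+\eps a$ with $\eps=10^{-4}$. Before the first round, trader~1 learns $a$. Before the second round, traders~2 and~3 learn $a$, and trader~4 learns $u+a$.

\begin{proposition}\label{prop:bluff}
This market has no linear equilibrium in pure strategies.
\end{proposition}
\begin{proof}
Suppose that there is one. In the first round trader~1 orders $\beta a$ for some $\beta\in\R$, and the others order nothing. Put $\kappa=\beta/(1+\beta^2)$ and $\tilde a=a-\kappa y_1$. Then $\tilde a$ is independent of $y_1$ and has variance $S=1/(1+\beta^2)$, and $p_1=\eps\kappa y_1$. Proposition~\ref{prop:foc} gives $\kappa\ge0$, $\lambda:=\Lambda_2\ge0$, and
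\begin{equation}\label{eq:last}
\E^j_2[v-p_2]=\lambda x^j_2,\qquad j=1,\dots,4.
\end{equation}
If $\lambda=0$ then $p_2=p_1$, and \eqref{eq:last} for $j=4$ contradicts $\E[(v-p_1)(u+\tilde a)]=1+\eps S$. Hence $\lambda>0$.

Conditioning \eqref{eq:last} on $y_1$ gives $\E[x^j_2\mid y_1]=0$, so $p_2=p_1+\lambda y_2$. It also follows that $\lambda x^j_2=P\tilde a$ for $j\le3$ and $\lambda x^4_2=R(u+\tilde a)$, for some constants $P,R$. Equations \eqref{eq:last} and \eqref{eq:account} now read
\[
4P+R=\eps,\qquad 3SP+2(1+S)R=1+\eps S,\qquad\lambda^2=3SP^2+(1+S)R^2.
\]
Therefore $P=-(1-\eps(2+S))/(8+5S)\in[-\tfrac18,-\tfrac1{26}]$ and $\lambda\le1$.

A unit order in the first round moves $p_2$ by $G^1_{21}=\kappa(\eps-2P-R)=2P\kappa$ if it comes from trader~1, and by $G^4_{21}=\kappa(\eps-3P)$ if it comes from trader~4. Equation \eqref{eq:fredholm} for trader~1 and $t=1$ is
\[
\eps(1-\kappa\beta)=\eps\kappa\beta+\frac{2P^2\kappa}{\lambda}(1-\kappa\beta),\qquad\text{that is,}\qquad\lambda\eps(1-\beta^2)=2P^2\kappa.
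\]
Thus $0<\beta<1$, and $\beta\le2\kappa\le\lambda\eps/P^2\le676\,\eps<1/3$. On the other hand, $H^4$ is nonnegative definite, so $\kappa^2(\eps-3P)^2\le4\lambda\eps\kappa$. This gives
\[
9P^2\le(\eps-3P)^2\le\frac{4\lambda\eps}{\kappa}=\frac{8P^2}{1-\beta^2},
\]
which forces $\beta\ge1/3$, a contradiction.
\end{proof}

\begin{remark}
Gaussian randomization by insiders appears in Huddart, Hughes and Levine \cite{HHL}, where trades must be disclosed, and in Yang and Zhu \cite{YZ}, where rivals receive signals about individual orders. In our example only the aggregate order flow is ever observed.
\end{remark}

\subsection{A duopoly with logarithmic price discovery}
Let $N=2$ and $v=s^1+s^2$, where $s^1,s^2$ are independent with variance $1/2$ and are received before the first round. Then $\bar v=v$ and $d=B=1$. This is a case of the model of \cite{FV96}, and we use the form of equilibrium proposed there. The estimate below is a discrete analogue of the logarithmic decay of the conditional variance near the terminal time in the solution of \cite{BCW}.

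\begin{proposition}\label{prop:sharp}
This market has pure linear equilibria, one for each $T$, which satisfy $\|v-p_T\|^2\ge(1-o(1))/\log T$ as $T\to\infty$.
\end{proposition}
\begin{proof}
Consider $x^i_t=\beta_t(s^i-p_{t-1}/2)$ and $p_t=p_{t-1}+\lambda_ty_t$, with $p_0=0$ and $\beta_t>0$. Set
\[
h_0=1,\quad h_t=h_{t-1}+\beta_t^2,\quad\lambda_t=\frac{\beta_t}{h_t},\quad c_t=\lambda_t\beta_t=1-\frac{h_{t-1}}{h_t},\quad\gamma_t=1-\frac{c_t}2.
\]
Since $y_t=\beta_t(v-p_{t-1})+z_t$, prices are efficient and $\|v-p_t\|^2=1/h_t$. For both traders $G_{kt}=\lambda_t\gamma_{t+1}\cdots\gamma_k$.

\emph{Step 1: the Fredholm equation.} Equation \eqref{eq:fredholm} is equivalent to
\[
\delta^i_t/\lambda_t=x^i_t+\gamma_{t+1}\E^i_t[\delta^i_{t+1}]/\lambda_{t+1}.
\]
Here and below, terms with index $T+1$ are omitted. Let $Z_t=\E^i_t[v-p_{t-1}]$. The variable $s^1-s^2$ is standard normal and independent of $(v,y)$, so $Z_t=(2s^i-p_{t-1})/(1+h_{t-1})$. Hence
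\[
x^i_t=\tfrac12\beta_t(1+h_{t-1})Z_t,\qquad\delta^i_t=(1-c_t)Z_t,\qquad\E^i_t[\delta^i_{t+1}]=(1-c_{t+1})\delta^i_t,
\]
and \eqref{eq:fredholm} holds provided that
\begin{equation}\label{eq:rec}
\frac{c_t}{2(1-c_t)}+\frac{c_th_t}2+\gamma_{t+1}(1-c_{t+1})\frac{\lambda_t}{\lambda_{t+1}}=1,\qquad\lambda_t=\sqrt{c_t/h_t}.
\end{equation}
Given $h_T>0$, we solve \eqref{eq:rec} backwards. Its left-hand side increases strictly from $0$ to $\infty$ as $c_t$ runs through $(0,1)$. This determines $c_t$ and $h_{t-1}=(1-c_t)h_t$ as continuous functions of $h_T$. Moreover $0<h_t-h_{t-1}=c_th_t\le2$. By the intermediate value theorem, some $h_T$ yields $h_0=1$.

\emph{Step 2: concavity.} If $q=Gx$ and $q_0=0$, then
\[
x\cdot Hx=\sum_tq_t(q_t-\gamma_tq_{t-1})/\lambda_t=q\cdot Mq,
\]
where $M$ is symmetric with nonpositive off-diagonal entries. For $q^*_t=1/h_t$, equation \eqref{eq:rec} gives
\[
2\lambda_th_t(Mq^*)_t\ge2-\frac{\gamma_t}{1-c_t}-\gamma_{t+1}(1-c_{t+1})\frac{\lambda_t}{\lambda_{t+1}}=\frac{c_th_t}2>0.
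\]
The matrix $(q^*_tM_{tk}q^*_k)$ is thus strictly diagonally dominant, and $H$ is positive definite. By Proposition~\ref{prop:foc} we have an equilibrium.

\emph{Step 3: the rate.} Since $\gamma_{t+1}\ge1-c_{t+1}=h_t/h_{t+1}$, equation \eqref{eq:rec} implies
\[
\lambda_t/\lambda_{t+1}\le e^{-(h_t-h_{t-1})/2}(h_{t+1}/h_t)^2.
\]
Multiplying these inequalities and using $\beta_T^2\le2$ and $h_t\ge1$, we obtain $\beta_t^2\le2h_T^2e^{h_{t-1}-h_{T-1}}$. Therefore
\[
e^{-1}-e^{-h_T}\le\sum_{t=1}^T\beta_t^2e^{-h_{t-1}}\le2Th_T^2e^{2-h_T},
\]
which gives $h_T\le(1+o(1))\log T$.
\end{proof}

\section{Proofs of Section~\ref{sec:finite}}\label{sec:pf-finite}
We first describe the orders available to a single trader.

\begin{lemma}\label{lem:linear}
Fix a linear pricing rule and linear strategies of the traders $j\ne i$.
\begin{enumerate}
\item[(i)] The order sequences generated by strategies of trader $i$ are exactly the $(\G^i_t)$-adapted ones.
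\item[(ii)] Those generated by linear strategies are exactly the sequences $Qy^{i,0}+\xi+\nu$ with $(Q,\xi,\nu)$ a linear triple. The strategy is obtained by multiplying each entry of this triple on the left by $(I+Q\Psi^i)^{-1}$.
\item[(iii)] The supremum of $J^i$ over linear strategies equals its supremum over all strategies with square-integrable orders.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $y=y^{i,0}+\Psi^ix$ with $\Psi^i$ Volterra. By induction on $t$, given $(s^i_{\le t},r_{<t},\theta^i)$, each of $y_{<t}$ and $y^{i,0}_{<t}$ is a measurable function of the other. This proves (i).

For (ii), the equation $x=Ky+\xi+\nu$ is equivalent to $x=(I-K\Psi^i)^{-1}(Ky^{i,0}+\xi+\nu)$. Likewise $x=Qy^{i,0}+\xi+\nu$ is equivalent to $x=(I+Q\Psi^i)^{-1}(Qy+\xi+\nu)$. Multiplication by a Volterra matrix preserves linear triples.

For (iii), if $H^i$ has a negative eigenvalue, then orders of the form $x=\nu$ already make $J^i$ arbitrarily large. Otherwise let $x$ be adapted and square integrable. Let $x'_t$ be the coordinatewise projection of $x_t$ onto the closed span of the Gaussian variables generating $\G^i_t$. Then $x'$ has the form in (ii). Any element of the Gaussian space of the model which is orthogonal to that span is independent of $\G^i_t$. Hence $x-x'$ is orthogonal to the whole Gaussian space, and
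\[
J^i(x)=J^i(x')-\E[(x-x')\cdot H^i(x-x')]\le J^i(x').\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:foc}]
For adapted square-integrable $h$,
\[
J^i(x+h)-J^i(x)=\E[(b^i-2H^ix)\cdot h]-\E[h\cdot H^ih].
\]
This is nonpositive for all $h$ if and only if $H^i$ is nonnegative definite and $\E^i_t[(b^i-2H^ix)_t]=0$ for all $t$, which is \eqref{eq:fredholm}. The second form follows from $v_t-p_t=(b^i-G^ix)_t$.
\end{proof}

We prove Proposition~\ref{prop:coercive} in a form which allows small trading costs and small optimization errors. For $\mu\ge0$ let $J^i_\mu(x)=J^i(x)-\mu\|x\|^2$. A profile of linear strategies with efficient linear prices is an \emph{$\eta$-equilibrium} if for each $i$ there is $\mu_i\in[0,\eta]$ such that $J^i_{\mu_i}(x^i)\ge\sup_xJ^i_{\mu_i}(x)-\eta$. Proposition~\ref{prop:coercive} is the case $\eta=0$ of the following lemma.

\begin{lemma}\label{lem:key}
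Identity \eqref{eq:account} holds for every linear profile with efficient prices. In an $\eta$-equilibrium, the left-hand side of \eqref{eq:key} is at most
\[
4(V_t+N\eta)\big(e\cdot\Lambda_te+\eta|e|^2\big),
\]
and both factors are nonnegative.
\end{lemma}
\begin{proof}
Efficiency gives $\E[(v_t-p_t)y_t^\top]=0$. The noise $z_t$ is independent of $v_t$, $\rho_t$, $y_{<t}$ and the orders $x^j_t$, so $\E[(v_t-p_t)z_t^\top]=-\Lambda_t\Xi_t$. Subtracting these equations and conditioning yields \eqref{eq:account}. In particular, the continuation profits
\[
V^i_t=\sum_{k\ge t}\E[x^i_k\cdot(v_k-p_k)]
\]
satisfy $\sum_iV^i_t=V_t$.

Now consider an $\eta$-equilibrium and put $q=e\cdot\Lambda_te+\eta|e|^2$. Then $q\ge0$, since otherwise a large multiple of $e$, ordered in round $t$ alone, would make $J^i_{\mu_i}$ arbitrarily large. Let $m^i=\delta^i_t+\Lambda_tx^i_t$ and $c\in\R$. Suppose that trader $i$ keeps her orders before round $t$, orders $a=c(e\cdot m^i)e$ in round $t$, and then stops. The price in round $t$ becomes $p_t+\Lambda_t(a-x^i_t)$. Her profit in that round, net of costs, is
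\[
\E\big[a\cdot m^i-a\cdot\Lambda_ta-\mu_i|a|^2\big]\ge(c-c^2q)\|e\cdot m^i\|^2.
\]
It cannot exceed $V^i_t+\eta$. Summing over $i$ and writing $X=\sum_i\|e\cdot m^i\|^2$, we find that $(c-c^2q)X\le V_t+N\eta$ for all $c$. Hence $V_t+N\eta\ge0$ and $X\le4q(V_t+N\eta)$. Finally, expanding the squares and using \eqref{eq:account} for the cross terms gives
\[
X=\sum_i\|e\cdot\delta^i_t\|^2+\sum_i\|e\cdot\Lambda_tx^i_t\|^2+2\,e\cdot\Lambda_t\Xi_t\Lambda_t^\top e,
\]
which is the left-hand side of \eqref{eq:key}.
\end{proof}

The next lemma turns bounds on orders into bounds on strategies.

\begin{lemma}\label{lem:noise}
Let $y$ be the order flow of a linear profile with $\|y_{\le t}\|\le R$. There is a constant $C$, depending only on $R$ and $\Xi_1,\dots,\Xi_t$, such that
\[
|A|+\|\chi\|\le C\|Ay_{\le t}+\chi\|
\]
for every matrix $A$ and every square-integrable function $\chi$ of $(v,s,r,\theta)$.
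\end{lemma}
\begin{proof}
Let $K,\xi,\nu$ denote the sums over $i$ of $K^i,\xi^i,\nu^i$. Then
\begin{equation}\label{eq:y}
y=(I-K)^{-1}(\xi+\nu+z).
\end{equation}
Given $(v,s,r,\theta)$, the covariance matrix of $y_{\le t}$ therefore has determinant $\prod_{k\le t}\det\Xi_k$. Its trace is at most $R^2$, so its smallest eigenvalue is at least some $c>0$ with the stated dependence. Thus $\|Ay_{\le t}+\chi\|^2\ge c|A|^2$, and $\|\chi\|\le\|Ay_{\le t}+\chi\|+R|A|$.
\end{proof}

Pricing rules and profits depend on $\nu^i$ only through its covariance $\Sigma^i$. We therefore identify a linear strategy with $\pi^i=(K^i,\xi^i,\Sigma^i)$, which ranges over a closed convex subset of a finite-dimensional space. Its size in round $t$ is the convex function
\[
[\pi^i]_t=\sum_{k<t}|K^i_{tk}|^2+\|\xi^i_t\|^2+\tr\Sigma^i_{tt}.
\]
Lemma~\ref{lem:noise} has two consequences.
\begin{enumerate}
\item[(B)] Bounds on $\|y_{<t}\|$ and $\|x^i_t\|$ imply a bound on $[\pi^i]_t$.
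\item[(C)] The coordinates of $y_{\le t}$, together with a basis of any fixed space of linear functions of $(s,r)$, have a nonsingular Gram matrix. By the normal equations, each profile $\pi$ has a unique efficient linear pricing rule, and this rule is continuous in $\pi$. The same argument applies to $y^{i,0}$, which is also the order flow of a linear profile. Hence $\E^i_t[b^i_k]=Ay^{i,0}_{<t}+\chi$, with $\chi$ linear in $(s^i_{\le t},r_{<t})$ and $(A,\chi)$ continuous in $\pi$.
\end{enumerate}
In (C) we used that $b^i$ and $y^{i,0}$ do not involve $\theta^i$.

We call the market \emph{reduced} if, for every $t$, $\Xi_t=I$ and $g_t$ has a nonsingular covariance matrix. Rounds with $d_t=0$ are allowed. In a reduced market with efficient prices we have $\Lambda_t=\E[p_tz_t^\top]$, so Bessel's inequality gives
\begin{equation}\label{eq:Lbound}
|\Lambda_t|\le\|v_t\|,\qquad V_t\le\sum_{k=1}^T\sqrt{d_k}\,\|v_k\|.
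\end{equation}

\begin{lemma}\label{lem:approx}
A reduced market has an $\eta$-equilibrium for every $\eta>0$.
\end{lemma}
\begin{proof}
We may assume that $D\ge1$. Fix $\eps\in(0,1]$.

\emph{Step 1: a regularized best response.} Given a linear profile $\pi$, take its efficient pricing rule and fix a trader $i$. Let $\lambda^-\ge0$ be the negative part of the smallest eigenvalue of $H^i$. Set
\[
\ell=\Big(\sum_t\big\|\E^i_t[b^i_t]\big\|^2\Big)^{1/2},\qquad\mu_i=\lambda^-+\eps^2(1+\ell),\qquad\hat H=H^i+\mu_iI.
\]
These are continuous in $\pi$, and $\hat H\succeq\eps^2(1+\ell)I$. Thus $J^i_{\mu_i}$ has a unique adapted maximizer $\bar x$, and $\E^i_k[(b^i-2\hat H\bar x)_k]=0$ for all $k$.

We solve this Fredholm equation by the truncation method of \cite{ANT,ANV,NT}. Conditioning the equations with $k\ge t$ on $\G^i_t$ gives
\[
\E^i_t[\bar x_{\ge t}]=\big(\hat H_{\ge t,\ge t}\big)^{-1}\Big(\tfrac12\E^i_t[b^i_{\ge t}]-\hat H_{\ge t,<t}\,\bar x_{<t}\Big),
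\]
where the truncated matrix is invertible because $\hat H$ is positive definite. The first block of this identity determines $\bar x_t$ recursively. By (C), $\bar x=Qy^{i,0}+\xi$ for a linear triple $(Q,\xi,0)$ which is continuous in $\pi$.

We add the noise $\zeta\sim N(0,\eps\hat H^{-1})$, generated linearly from $\theta^i$. This form of randomization is familiar from entropy-regularized control \cite{WZZ}. Let $F^i(\pi)$ be the linear strategy which produces the orders $\bar x+\zeta$ against $\pi^{-i}$. By Lemma~\ref{lem:linear}(ii), $F^i$ is continuous. Since $\zeta$ is independent of $(b^i,\bar x)$,
\begin{equation}\label{eq:loss}
J^i_{\mu_i}(\bar x+\zeta)=J^i_{\mu_i}(\bar x)-\eps D.
\end{equation}

\emph{Step 2: a fixed point.} Testing the Fredholm equation with $\bar x$ gives $2\eps^2(1+\ell)\|\bar x\|^2\le\ell\|\bar x\|$. Also $\|\zeta\|^2\le D/\eps$. Hence $\|\bar x+\zeta\|\le R_\eps$ for a constant $R_\eps$ which does not depend on $\pi$.

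We choose constants $M_1,\dots,M_T$ recursively. Suppose that $[\pi^j]_k\le M_k$ for all $j$ and all $k<t$. In the profile $(F^i(\pi),\pi^{-i})$, the norm $\|y_{<t}\|$ is then bounded in terms of $R_\eps$ and $M_1,\dots,M_{t-1}$. By (B), there is $M_t$ such that $[F^i(\pi)]_t\le M_t$ for all such $\pi$ and all $i$. It follows that $F=(F^1,\dots,F^N)$ maps the nonempty compact convex set
\[
\big\{\pi:[\pi^j]_t\le M_t\text{ for all }j,t\big\}
\]
into itself. By Brouwer's theorem it has a fixed point.

\emph{Step 3: the costs $\mu_i$ are small.} Below, $C$ denotes constants independent of $\eps$. At the fixed point, \eqref{eq:account} and \eqref{eq:Lbound} give $\sum_iJ^i=V_1\le C$. By \eqref{eq:loss},
\[
J^i\ge J^i_{\mu_i}(\bar x)+\mu_i\|\zeta\|^2-\eps D,
\]
and the first two terms on the right are nonnegative. Both are therefore at most $C$, for every $i$.

Ordering $\E^i_t[b^i_t]/(2|\Lambda_t|+2\mu_i)$ in round $t$ and nothing otherwise shows that
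\[
J^i_{\mu_i}(\bar x)\ge\frac{\|\E^i_t[b^i_t]\|^2}{4(|\Lambda_t|+\mu_i)}.
\]
With \eqref{eq:Lbound} this gives $\ell^2\le C(1+\mu_i)$. If $\lambda^->0$, then $\eps^2(1+\ell)$ is an eigenvalue of $\hat H$, so $\|\zeta\|^2\ge1/(\eps(1+\ell))$ and $\mu_i\le C\eps(1+\ell)$. If $\lambda^-=0$, the last bound holds by the definition of $\mu_i$. In both cases $\mu_i\le C\eps(1+\sqrt{\mu_i})$, and hence $\mu_i\le C\eps$. By \eqref{eq:loss}, the fixed point is a $C\eps$-equilibrium.
\end{proof}

The constants $M_t$ above depend on $\eps$. We now use Lemma~\ref{lem:key} to obtain bounds which do not.

\begin{lemma}\label{lem:uniform}
Consider a reduced market and let $\bar V>0$. For each $t$ there are constants $\eta_t,C_t>0$, depending only on $\bar V$, $N$ and the law of $(v_{\le t},s_{\le t},r_{\le t})$, with the following property. Every $\eta$-equilibrium with $\eta\le\eta_t$ and $V_1,\dots,V_t\le\bar V$ satisfies
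\[
e\cdot\Lambda_te\ge|e|^2/C_t\quad\text{for all }e,\qquad[\pi^i]_t\le C_t\quad\text{for all }i.
\]
\end{lemma}
\begin{proof}
We argue by induction on $t$, and take $\eta_t\le\eta_{t-1}$ with $\eta_0=1$. All constants have the stated dependence. With the notation of \eqref{eq:y}, the induction hypothesis bounds $\|y_{<t}\|$, $\|x^i_{<t}\|$ and $\|(\xi+\nu+z)_{<t}\|$. If $d_t=0$ there is nothing to prove. Otherwise fix a unit vector $e$, let $\alpha\ge0$ be the square root of the left-hand side of \eqref{eq:key}, and put $w=e\cdot(v_t-p_t)$. We show that $\alpha$ is bounded away from zero.

The variable $w$ is orthogonal to $y_{\le t}$ and $r_{\le t}$. Moreover,
\begin{equation}\label{eq:w}
|\E[wX]|=|\E[(e\cdot\delta^i_t)X]|\le\alpha\|X\|\quad\text{for every $\G^i_t$-measurable }X\in L^2.
\end{equation}
Since $z_k=y_k-\sum_ix^i_k$, it follows that $|\E[wz_{<t}]|\le C\alpha$. By \eqref{eq:y}, there is a deterministic vector $a$ such that
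\[
e\cdot(p_t-\rho_t)=U+a\cdot(\xi+\nu+z)_{<t},\qquad U=e\cdot\Lambda_ty_t.
\]
The definition of $\alpha$ gives $\|U\|\le(N+1)\alpha$. As $z$ is independent of $(v_t,\rho_t,\xi,\nu)$,
\[
\E[wz_{<t}]=-\E[Uz_{<t}]-a.
\]
Hence $|a|\le C\alpha$, and so $\|e\cdot(p_t-\rho_t)\|\le C\alpha$.

Next, $e\cdot g_t$ is the sum of a linear function of $r_{\le t}$ and of linear functions of $s^1_{\le t},\dots,s^N_{\le t}$, each of norm at most $C$. By \eqref{eq:w}, $|\E[w\,(e\cdot g_t)]|\le C\alpha$. Since $g_t$ is orthogonal to $\rho_t$,
\[
\|e\cdot g_t\|^2=\E\big[\big(e\cdot(v_t-\rho_t)\big)(e\cdot g_t)\big]=\E\big[\big(w+e\cdot(p_t-\rho_t)\big)(e\cdot g_t)\big]\le C\alpha.
\]
The market is reduced, so $\alpha\ge c>0$ uniformly in $e$.

Lemma~\ref{lem:key} now gives $c^2\le4(\bar V+N)(e\cdot\Lambda_te+\eta)$. This proves the first assertion when $\eta_t$ is small enough. Lemma~\ref{lem:key} and $|\Lambda_t|\le\|v_t\|$ also bound $\|\Lambda_tx^i_t\|$. By the first assertion $\|x^i_t\|$ is bounded, and (B) completes the induction.
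\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
\emph{Step 1: reduced markets.} By Lemma~\ref{lem:approx} there are $(1/n)$-equilibria $\pi_n$. By Lemma~\ref{lem:uniform} and \eqref{eq:Lbound}, a subsequence converges to a linear profile $\pi$. By (C), the pricing rules converge to the efficient rule of $\pi$. Fix a linear strategy $\tau$ of trader $i$, and let $x_n$ be the orders which it generates against $\pi_n^{-i}$. These are bounded in $L^2$, and under the pricing rule of $\pi_n$,
\[
J^i(\tau,\pi_n^{-i})-\|x_n\|^2/n\le J^i(\pi_n)+1/n.
\]
Profits are continuous in the linear strategies and the pricing rule, so $J^i(\tau,\pi^{-i})\le J^i(\pi)$. By Lemma~\ref{lem:linear}(iii), $\pi$ is an equilibrium.

\emph{Step 2: general markets.} For invertible matrices $L_t$, the substitution
\[
(x^i_t,z_t,y_t)\mapsto L_t^{-1}(x^i_t,z_t,y_t),\qquad(v_t,p_t)\mapsto L_t^\top(v_t,p_t)
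\]
preserves profits, information and efficiency, and replaces $\Lambda_t$ by $L_t^\top\Lambda_tL_t$. Taking $L_t=\Xi_t^{1/2}O_t$ with a suitable orthogonal matrix $O_t$, we may assume that $\Xi_t=I$ and that $g_t$ has a diagonal covariance matrix. If all these covariances are nonsingular, the market is reduced. The second assertion of the theorem then follows from Lemma~\ref{lem:uniform} with $\eta=0$.

In general, mark with a double prime the coordinates in which $g_t$ vanishes. Deleting these assets leaves a reduced market, which has an equilibrium by Step~1. We extend it as follows. Nobody trades the deleted assets, their order flow is ignored, and their price is $p''_t=\E[v''_t\mid r_{\le t}]$. Since $g''_t=0$,
\begin{equation}\label{eq:deleted}
\E[v''_t-p''_t\mid s_{\le t},r_{\le t},z,\theta]=0.
\end{equation}
This shows that $p''$ is efficient. The other prices remain efficient because $y''=z''$ is independent of the reduced market.

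Under any deviation, the orders of round $t$ are functions of $(s_{\le t},r_{\le t},z,\theta)$. By \eqref{eq:deleted}, orders in the deleted assets earn zero expected profit. They affect neither prices nor the other traders. Conditionally on $z''$, the remaining orders of the deviator form a strategy in the reduced market, and so cannot improve on her equilibrium profit.
\end{proof}

\section{Proofs of Section~\ref{sec:infinite}}\label{sec:pf-infinite}
\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Let $\pi_T$ be the equilibrium constructed above for the first $T$ rounds. The reduction in Step~2 of that proof is carried out round by round, so we can use the same one for all $T$. It does not change $V_t$.

Prices form a martingale with $p_0=0$, and $\tr(\Lambda_k\Xi_k)=\E[(p_k-p_{k-1})\cdot z_k]$. By the Cauchy--Schwarz inequality,
\[
V_t\le\omega_t:=\|v\|\Big(\sum_{k\ge t}\tr\Xi_k\Big)^{1/2}
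\]
for all $T$, and $\omega_t\to0$. Each trader can stop trading at any time, so her continuation profit satisfies $0\le V^i_t\le V_t\le\omega_t$.

By Lemma~\ref{lem:uniform} with $\bar V=\omega_1$, the parameters of each fixed round are bounded uniformly in $T$. Along a diagonal subsequence they converge in every round. The limiting covariances are nonnegative definite and can be realized by linear functions of $\theta^i$. We obtain a linear profile $\pi$, and by (C) the pricing rules converge in every round to the efficient rule of $\pi$.

Let $\tau$ be a linear strategy of trader $i$ and let $n\le m\le T$. She can follow $\tau$ for $n$ rounds and then stop. Hence
\[
J^i_n(\tau,\pi_T^{-i})\le J^i_m(\pi_T)+\omega_{m+1},\qquad|J^i_m(\pi_T)-J^i_n(\pi_T)|\le\omega_{n+1}.
\]
Both inequalities pass to the limit $T\to\infty$. By the second, $J^i_m(\pi)$ converges to a finite limit $J^i$. By the first, $J^i_n(\tau,\pi^{-i})\le J^i$ for all $n$. Lemma~\ref{lem:linear}(iii), applied to the first $n$ rounds, extends this to all strategies with square-integrable orders.
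\end{proof}

\section{Proofs of Section~\ref{sec:conv}}\label{sec:pf-conv}
\begin{proof}[Proof of Theorem~\ref{thm:rate}]
The proof of Lemma~\ref{lem:key} uses only deviations which stop after round $t$, so \eqref{eq:key} also holds in the infinite-horizon game. Summing it over an orthonormal basis gives the first inequality in
\begin{equation}\label{eq:two}
\sum_i\|\delta^i_t\|^2\le4V_t\tr\Lambda_t,\qquad\sigma_t^2(\tr\Lambda_t)^2\le d\,\|p_t-p_{t-1}\|^2.
\end{equation}
The second follows from $\sigma_t^2\tr\Lambda_t=\E[(p_t-p_{t-1})\cdot z_t]$, where $p_0=0$. Recall also that $\tr\Lambda_t\ge0$.

(i) Let $\Delta_t=\|v-p_t\|^2-\|v-\bar v\|^2$. Then $\Delta_0=\|\bar v\|^2\le B$ and $\Delta_{t-1}-\Delta_t=\|p_t-p_{t-1}\|^2$. We may assume that $\Delta_T>0$. By efficiency,
\[
\|v-p_t\|^2=\E[(v-p_t)\cdot v]\le\tfrac12\|v-p_t\|^2+\tfrac12\|v-\bar v\|^2+\E[(v-p_t)\cdot\bar v].
\]
Since $\bar v^i$ is known to trader $i$, this yields $\Delta_t\le2\sum_i\E[\delta^i_t\cdot\bar v^i]$. Put $a_t=\sigma\tr\Lambda_t$. The Cauchy--Schwarz inequality and \eqref{eq:two} give
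\[
\Delta_t^2\le16B\,a_t\sum_{k\ge t}a_k,\qquad a_t^2\le d(\Delta_{t-1}-\Delta_t).
\]
Hardy's inequality states that the running averages of a sequence have $\ell^2$-norm at most twice that of the sequence. Applying it to $a_T,a_{T-1},\dots,a_{n+1}$, we find for $0\le n\le T$ that
\[
\sum_{t>n}\frac{\Delta_t^2}{T-t+1}\le32B\sum_{t>n}a_t^2\le32dB(\Delta_n-\Delta_T).
\]
Set $c=1/(32dB)$ and $F_n=\Delta_T+c\sum_{t>n}\Delta_t^2/(T-t+1)$. We have shown that $0<F_n\le\Delta_n\le B$. For $n\ge1$ and $k=T-n+1$, it follows that $F_{n-1}\ge F_n+cF_n^2/k$, and therefore
\[
\frac1{F_n}-\frac1{F_{n-1}}\ge\frac{c/k}{1+cF_n/k}\ge\frac1{33dB\,k}.
\]
Summing over $n=1,\dots,T$ and using $F_T=\Delta_T$ gives $1/\Delta_T\ge\log(T+1)/(33dB)$.

(ii) The traders' profit series converge, so $V_t$ decreases to $0$. We claim that $\liminf_tV_t\tr\Lambda_t=0$. Otherwise $V_t\tr\Lambda_t\ge c>0$ for all large $t$. Since $V_t-V_{t+1}=\sigma_t^2\tr\Lambda_t$, for all large $n$ we would have
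\[
1\le\sum_{t\ge n}\frac{V_t-V_{t+1}}{V_t}\le\frac1c\sum_{t\ge n}\sigma_t^2(\tr\Lambda_t)^2\le\frac dc\sum_{t\ge n}\|p_t-p_{t-1}\|^2.
\]
This is impossible, because $p$ is a martingale bounded in $L^2$.

By \eqref{eq:two}, all the $\delta^i_t$ therefore tend to $0$ in $L^2$ along a common subsequence. Let $p_\infty$ be the $L^2$-limit of the prices. For $t\ge k$ we have $\E[(v-p_t)(s^i_k)^\top]=\E[\delta^i_t(s^i_k)^\top]$, so $v-p_\infty$ is orthogonal to every signal. By efficiency it is also orthogonal to the news and to $p_\infty$. Let $v^*=\E[v\mid s,r]$. Then $v-p_\infty$ is orthogonal to $v^*-p_\infty$. So is $v-v^*$, which is independent of $(s,r,z,\theta)$. Subtracting gives $\|v^*-p_\infty\|=0$.
\end{proof}

\end{document}
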